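\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{definition}
\newtheorem{pa}[thm]{}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newenvironment{assumption}{\begin{quote}\itshape}{\end{quote}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\AGL}{AGL}
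\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{On the Inductive McKay--Navarro Condition in Type $\mathsf{A}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Navarro's Galois refinement of the McKay conjecture was reduced by Navarro, Sp\"ath and Vallejo to an inductive condition on simple groups. We verify this condition for all the simple groups $\PSL_n(q)$ and $\PSU_n(q)$ and all primes, apart from three groups with exceptional Schur multiplier at the prime $3$. We deduce the conjecture itself, including local Schur indices, for the finite linear and unitary groups at odd non-defining primes.
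\end{abstract}

\maketitle

\section{Introduction}

\begin{pa}
Let $\ell$ be a prime. We write $\Irr_{\ell'}(G)$ for the set of irreducible characters of a finite group $G$ whose degree is prime to $\ell$. We write $\cH_\ell$ for the group of automorphisms of $\Q^{\mathrm{ab}}$ which act on the $\ell'$-roots of unity as a power of $\zeta\mapsto\zeta^\ell$. This article concerns the following conjecture from \cite{Nav04}.
\end{pa}

\begin{conj}[Navarro]\label{conj}
If $P$ is a Sylow $\ell$-subgroup of $G$, then there is an $\cH_\ell$-equivariant bijection $\Irr_{\ell'}(G)\to\Irr_{\ell'}(N_G(P))$.
\end{conj}

\begin{pa}
For $\ell=2$ the conjecture predicts that one element of $\cH_2$ detects whether $P$ is self-normalising. Schaeffer Fry and Taylor \cite{SFT} proved the statements on simple groups needed for this prediction in type $\mathsf A$ and in characteristic $2$, and Schaeffer Fry \cite{SF19} completed its proof. Since then the McKay conjecture has become a theorem \cite{CS26}, and Conjecture \ref{conj} has been reduced to the \emph{inductive McKay--Navarro condition} \cite{NSV}. This condition is known for $\ell=2$ \cite{RS} and in defining characteristic \cite{Ruh21,Joh22}. For type $\mathsf C$ see the recent preprint \cite{Ruh26}.
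\end{pa}

\begin{pa}
The condition has two parts. It asks for an equivariant bijection, and it asks that Galois automorphisms act in the same way on the extensions of corresponding characters. The closest earlier work is that of Ruhstorfer, Schaeffer Fry, Sp\"ath and Taylor \cite{RSST}. At odd non-defining primes they prove the first part in type $\mathsf A$, using local results of Petschick and Sp\"ath, and they prove both parts for unipotent characters. The second part for the remaining characters is left open there. We prove both parts together. As usual, $\eps=1$ indicates linear groups and $\eps=-1$ unitary groups.
\end{pa}

\begin{maintheorem}\label{thmA}
Let $S=\PSL_n^\eps(q)$ be simple and let $\ell$ be a prime dividing $|S|$. If $\ell=3$, assume that $S$ is not $\PSL_3(4)$, $\PSL_4(2)$ or $\PSU_6(2)$. Then $S$ satisfies the inductive McKay--Navarro condition for $\ell$.
\end{maintheorem}

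\begin{pa}
The reduction theorem needs the inductive condition for every simple group involved in $G$, so Theorem \ref{thmA} alone does not give Conjecture \ref{conj} even for $\SL_n(q)$. However, our local subgroups are $\ell$-solvable, and this gives the following.
\end{pa}

\begin{maintheorem}\label{thmB}
Let $\ell\nmid 2q$. Suppose that a finite group $Y$ has a quasisimple normal subgroup which is a quotient of $\SL_n^\eps(q)$, and that the factor group is $\ell$-solvable. Then Conjecture \ref{conj} holds for $Y$, with a bijection preserving Schur indices over $\Q_\ell$. In particular this applies to $\SL_n^\eps(q)$, to $\GL_n^\eps(q)$ and to all almost simple groups with socle $\PSL_n^\eps(q)$.
\end{maintheorem}

\begin{pa}
We attach to each character of $\GL_n^\eps(q)$ one cohomology class, which records at once the effect of group automorphisms, Galois automorphisms and multiplication by linear characters. Invariants of this kind go back to Turull \cite{Tur09}. Our main step is a closed formula for this class, Theorem \ref{thm:formula}. It comes from Kawanaka's generalised Gelfand--Graev representations (GGGRs), whose use for such questions is taken from \cite{CS17,SFT,RSST}. For unipotent characters the formula agrees with the rationality results of Dudas and Malle \cite{DuM}. The formula reduces the comparison of local and global classes to one calculation in $\GL_2^\eps(q)$ and a parity identity for partitions.
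\end{pa}

\begin{pa}
We do not prove Conjecture \ref{conj} for arbitrary finite groups. Our method relies on a multiplicity one property of GGGRs which is special to type $\mathsf A$. For the three groups excluded from Theorem \ref{thmA} we do treat $\SL_n^\eps(q)$, but not the other characters of the exceptional covering group.
\end{pa}

\begin{pa}
Section \ref{sec:cond} translates the inductive condition into the existence of a bimodule, and Section \ref{sec:cyclic} deals with cyclic Sylow subgroups. The cohomology class is defined in Section \ref{sec:class} and computed in Sections \ref{sec:gggr} and \ref{sec:rankone}. In Section \ref{sec:cores} we express it through cores and quotients of partitions. The main theorems are proved in Section \ref{sec:proof}.
\end{pa}

\section{The Inductive Condition for Simple Groups}\label{sec:cond}

\begin{assumption}
From now on $\ell$ is odd and $\Q^{\mathrm{ab}}$ is embedded in $\overline{\Q}_\ell$. We let $K$ be generated over $\Q_\ell$ by a root of unity of sufficiently divisible order, and put $\Gamma=\Gal(K/\Q_\ell)$.
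\end{assumption}

\begin{pa}[Notation]
Let $\mathcal O$, $\mathfrak m$ and $k$ be the valuation ring of $K$, its maximal ideal and its residue field. Characters take values in $K$, and $\cH_\ell$ acts on them through its surjection onto $\Gamma$. We write $V_\chi$ for a module affording $\chi$. Stabilisers are denoted by subscripts and cohomology groups are written multiplicatively. A simple group satisfies the inductive McKay--Navarro condition if its universal covering group satisfies the following, see \cite[Definitions 1.5 and 3.1]{NSV}.
\end{pa}

\begin{cond}\label{cond}
Let $G$ be quasisimple, $P$ a Sylow $\ell$-subgroup and $\Delta=\Aut(G)_P$. There are a $\Delta$-stable subgroup $N_G(P)\leqslant M<G$ and a $\Delta\times\cH_\ell$-equivariant bijection $\Omega:\Irr_{\ell'}(G)\to\Irr_{\ell'}(M)$ with the following property. Put $A=G\rtimes\Delta$ and $A'=M\rtimes\Delta$. For each $\chi$ there are projective representations $\cP$ of $A_\chi$ and $\cP'$ of $A'_\chi$ over $\Q^{\mathrm{ab}}$, associated to $\chi$ and $\Omega(\chi)$, such that:
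\begin{enumerate}
\item their factor sets take root of unity values and agree on $A'_\chi$;
\item they assign the same scalar to each element of $C_A(G)$;
\item for $a\in(A'\times\cH_\ell)_\chi$, the functions defined by $\cP^a\sim\mu_a\cP$ and $\cP'^a\sim\mu'_a\cP'$ agree on $A'_\chi$.
\end{enumerate}
\end{cond}

\begin{defn}
Let $N_G(P)\leqslant M\leqslant G$, and assume that the conjugacy class of $M$ is $\Aut(G)$-stable. Then $M$ is $\Delta$-stable by the Frattini argument. A \emph{McKay bimodule} for $(G,M)$ is a $(KG,KM)$-bimodule
\[
X=\bigoplus_{\chi\in\Irr_{\ell'}(G)}\Hom_K(V_{\Omega(\chi)},V_\chi),
\]
where $\Omega:\Irr_{\ell'}(G)\to\Irr_{\ell'}(M)$ is a bijection, together with a semilinear action of $\Aut(G)_M\times\Gamma$. We require that $a(gxm)=a(g)a(x)a(m)$, and that the inner automorphism given by $m\in M$ acts as $x\mapsto mxm^{-1}$.
\end{defn}

\begin{lem}\label{lem:bimodule}
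Suppose that $(G,M)$ has a McKay bimodule.
\begin{enumerate}
\item If $M\neq G$, then Condition \ref{cond} holds for $G$.
\item Assume that $M$ is $\ell$-solvable and that all automorphisms of $G/Z(G)$ lift to $G$. Then the conclusion of Theorem \ref{thmB} holds for every finite group $Y$ having a normal subgroup $G/Z$, with $Z\leqslant Z(G)$, whose factor group is $\ell$-solvable.
\end{enumerate}
\end{lem}

\begin{proof}
We may enlarge $K$ by extending scalars in $X$.

(1) The group $A'$ acts on $X$ through $\Aut(G)_M$. Hence $\Omega$ is equivariant, and $C_A(G)\leqslant A'$ acts trivially. Choose $\cP$ with entries in $\Q^{\mathrm{ab}}$ and with root of unity factor set \cite[Corollary 1.2]{NSV}. Each $h\in A'_\chi$ acts on the summand of $\chi$ by $x\mapsto\cP(h)x\cP'(h)^{-1}$ for a unique $\cP'(h)$. Then $\cP'$ is associated to $\Omega(\chi)$, and the first two requirements hold.

An element $(h,\sigma)$ fixing $\chi$ acts by $x\mapsto RxR'^{-1}$ with $R,R'$ semilinear. Its comparison function for $\cP$ is read off from an equation $R\cP(y)R^{-1}=\mu(y)\cP(hyh^{-1})$. Since we have a group action on $X$, the pair $R',\cP'$ satisfies this equation with the same $\mu$. Finally, $\cP'$ comes from a representation of a finite central extension, so it can be realised over $\Q^{\mathrm{ab}}$.

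(2) The map $\Omega$ preserves central characters, so we may pass to $G/Z$ and assume $Z=1$. The group $Y'=MN_Y(P)$ is $\ell$-solvable and contains a Sylow normaliser of $Y$. Let it act on the right of $KY\otimes_{KG}X$ by $(y\otimes x)h=yh\otimes h^{-1}(x)$. As in \cite{Mar96}, this bimodule gives a Morita equivalence between the parts of $KY$ and $KY'$ lying over $\Irr_{\ell'}(G)$ and $\Irr_{\ell'}(M)$. It is compatible with restriction to $G$ and $M$, so it matches $\Irr_{\ell'}(Y)$ with $\Irr_{\ell'}(Y')$. The action of $\Gamma$ descends it to $\Q_\ell$, so it preserves character fields and Schur indices over $\Q_\ell$. For $\ell$-solvable groups a McKay bijection preserving these two invariants exists by Turull's theorem \cite{Tur13}. We apply this to $Y'$. As $\Gamma$ is abelian, the resulting bijection can be chosen equivariant.
\end{proof}

\begin{pa}\label{pa:relative}
Let $N\leqslant H$ be finite groups. Let a finite group $\cW$ with a homomorphism to $\Gamma$ act semilinearly on $KH$. We assume that, up to roots of unity, it acts by automorphisms of $H$ stabilising $N$. We also assume that $\cW$ has a normal subgroup $N/Z$, with $Z\leqslant Z(H)$, which acts by conjugation and on which $\cW$ induces these automorphisms.

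Let $\chi\in\Irr(H)$ and $\psi\in\Irr(N)$ lie over the same character of $Z$ and have the same stabiliser. Each $a\in\cW_\chi$ acts on the simple bimodule $\Hom_K(V_\psi,V_\chi)$ by a compatible semilinear operator $R(a)$, unique up to a scalar. We normalise so that $R(na)(x)=nR(a)(x)n^{-1}$ for $n\in N$. The factor set of $R$ then defines a class
\[
c(\chi,\psi)\in H^2(\cW_\chi/(N/Z),K^\times).
\]
The same definition applies to simple modules over $k$.

Suppose that $\chi\mapsto\psi$ is an equivariant injection for which all these classes are trivial. Inducing from stabilisers, we obtain an action of $\cW$ on $\bigoplus\Hom_K(V_\psi,V_\chi)$ in which $N$ acts by conjugation.

We shall often use that the factor set of a projective semilinear action on a line is a coboundary. By taking determinants, the class of such an action on a space of dimension $m$ has order dividing $m$.
\end{pa}

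\section{Cyclic Sylow Subgroups}\label{sec:cyclic}

\begin{pa}
For cyclic Sylow subgroups Conjecture \ref{conj} is proved in \cite{Nav04}. The inductive condition without Galois automorphisms is proved in \cite{KS16}, and \cite{Che26} includes them when $|P|=\ell$ and the multiplier and outer automorphism group are trivial. We need the following version.
\end{pa}

\begin{prop}\label{prop:cyclic}
In \ref{pa:relative}, assume that a Sylow $\ell$-subgroup $P\neq1$ of $H$ is cyclic, that $N$ is the normaliser of each non-trivial subgroup of $P$, and that $P\leqslant[N,N]$. Then there is a $\cW$-equivariant bijection $\Irr_{\ell'}(H)\to\Irr(N)$, $\chi\mapsto\psi$, which preserves the characters of $Z(H)$ and satisfies $c(\chi,\psi)=1$.
\end{prop}

\begin{proof}
The set $\Irr_{\ell'}(H)$ is the union of the blocks with defect group $P$, and $Z(H)$ is an $\ell'$-group. So it is enough to treat one such block $B$, its Brauer correspondent $b$, and the group $\cW_B$. We use the following facts on cyclic blocks \cite{Dad66}, \cite[Chapter V]{Alp86}.
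\begin{enumerate}
\item[(i)] The Brauer tree of $b$ is a star. Its leaves are the characters trivial on $P$, and its centre is the exceptional vertex. The square of the Heller operator permutes the simple $b$-modules in a single cycle.
\item[(ii)] Sending a simple $B$-module $S$ to the head $S'$ of its Green correspondent is a bijection onto the simple $b$-modules. The space of stable $kN$-homomorphisms $S\to S'$ is a line.
\item[(iii)] For each exceptional $\chi$ in $B$ there are a unique exceptional $\psi$ in $b$ and a sign $\delta$ such that $\chi|_N-\delta\psi$ vanishes on $\ell$-singular elements. This is a bijection between the exceptional characters. If the exceptional multiplicity is $1$, then every $\chi$ in $B$ has this property.
\end{enumerate}
If the exceptional multiplicity exceeds $1$, the exceptional vertex of $B$ is canonical; when the tree has one edge, the non-exceptional character is the $\ell$-rational one. If the multiplicity is $1$, then $\delta$ is $\cW_B$-invariant and differs at adjacent vertices. So $\cW_B$ reverses no edge and hence fixes a vertex, which we declare exceptional.

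We match exceptional characters by (iii). For non-exceptional $\chi$, let $S$ be the edge at $\chi$ pointing towards the exceptional vertex, and let $\psi$ be the leaf lifting $S'$. This bijection is equivariant. Put $c=c(\chi,\psi)$.

Linear characters of $N$ have $\ell'$-order, and $\chi(1)\psi(1)$ is prime to $\ell$. Taking determinants on $\Hom_K(V_\psi,V_\chi)$ therefore shows that $c$ has $\ell'$-order.

Suppose that a subgroup $\cS$ of the stabiliser fixes a modular constituent $S$ of $\chi$, and that $S'$ is a constituent of $\psi$. Both have multiplicity one. So $V_\chi$ has a lattice with head $S$, unique up to scalars, and likewise for $V_\psi$ and $S'$. Hence $c|_\cS$ is represented by an $\mathcal O^\times$-valued cocycle whose reduction represents $c(S,S')$. By (ii), $c(S,S')=1$. Thus $c|_\cS$ comes from $H^2(\cS,1+\mathfrak m)$, which is an $\ell$-group, and so $c|_\cS=1$. This settles the non-exceptional characters.

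Let $\chi$ be exceptional. By (i) its stabiliser acts on the simple $b$-modules through a group acting freely, of order $t$ say. We have just seen that $c$ is trivial on the kernel of this action, so $c^t=1$. By (iii), $\chi|_N-\delta\psi$ is an integral combination of projective indecomposable characters, with coefficients constant on orbits. Those in $b$ each contain $\psi$ once. Hence $m=\dim\Hom_N(V_\psi,V_\chi)$ satisfies $m\equiv\delta\pmod t$. As $c^m=1$, we conclude that $c=1$.
\end{proof}

\section{Galois Automorphisms and Characters of $\GL_n^\eps(q)$}\label{sec:class}

\begin{assumption}
From now on $q=p^f$ with $p\neq\ell$. We put $Q=\eps q$ and let $d$ be the order of $Q$ modulo $\ell$.
\end{assumption}

\begin{pa}[The Basic Setup]
Let $\bG_m=\GL_m(\overline\F_p)$. Let $F_p$ raise matrix entries to the power $p$, let $\gamma$ be the inverse transpose, and let $E^\natural=\langle F_p\rangle\times\langle\gamma\rangle\cong\Z\times\Z/2$. Put $F=F_p^f$ if $\eps=1$ and $F=F_p^f\gamma$ if $\eps=-1$. We set
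\[
G_m=\bG_m^F=\GL_m^\eps(q),\quad E=E^\natural/\langle F\rangle,\quad \wh G_m=G_m\rtimes E,\quad C=G_1,\quad\Lambda=\Irr(C).
\]
We identify $C$ with the scalar matrices and write $\omega_\chi\in\Lambda$ for the central character of $\chi$. For $x=ge\in\wh G_m$ put $\det x=\det g$.

The group $E\times\Gamma$ acts on $\Lambda$ by $\lambda\mapsto\sigma\lambda e^{-1}$, and we put
\[
\cA=\Lambda\rtimes(E\times\Gamma).
\]
Its elements are always written $a=(\lambda,e,\sigma)$ and $a'=(\lambda',e',\sigma')$. It acts on the set $\Z\times\Lambda$ of \emph{pairs} by $a(m,\omega)=(m,\lambda^m\cdot\sigma\omega e^{-1})$. We call $(m,\omega)$ even or odd according to the parity of $m$.
\end{pa}

\begin{pa}
Call $\wh H\leqslant\wh G_m$ \emph{full} if $ge\mapsto(\det g,e)$ maps it onto $C\rtimes E$, and put $H=\wh H\cap G_m$. The group $\cA(H)=\Lambda\rtimes(\wh H\times\Gamma)$ is an extension of $\cA$ by $H$. We let $a=(\lambda,x,\sigma)\in\cA(H)$ act $\sigma$-semilinearly on $KH$ by
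\[
h\longmapsto\lambda(\det xhx^{-1})^{-1}\,xhx^{-1}.
\]
This induces an action of $\cA$ on $\Irr(H)$, in which $\lambda$ acts as multiplication by $\lambda\circ\det$.

Choose semilinear intertwiners $\rho(a):V_\chi\to V_{a\chi}$ with $\rho(ha)=h\rho(a)$ for $h\in H$. For $a'=(\lambda',x',\sigma')$ define the scalar $c(a,a')$ by
\begin{equation}\label{eq:class}
\rho(a)\rho(a')=c(a,a')\,\lambda(e(\det x'))^{-1}\rho(aa').
\end{equation}
The factor involving $\lambda$ is itself a cocycle, and it ensures that $c(a,a')$ depends only on the images of $a$ and $a'$ in $\cA$. We obtain a class
\[
c(\chi)\in H^2(\cA_\chi,K^\times).
\]
If $\psi$ is a character arising from a full subgroup $\wh N\leqslant\wh H$, and $\cW=\cA(N)$, then the class of \ref{pa:relative} is $c(\chi,\psi)=c(\chi)/c(\psi)$.
\end{pa}

\begin{pa}\label{pa:product}
Suppose that $\cS\leqslant\cA$ acts on a finite set $I$, and that classes $c_i\in H^2(\cS_i,K^\times)$ are permuted accordingly. We write $\prod_{i\in I}c_i$ for the product of their corestrictions to $\cS$, taken over orbit representatives. If the $c_i$ come from one cocycle with values in $\mathrm{Map}(I,K^\times)$, then by Shapiro's lemma this class is represented by the product of its components. This applies to \eqref{eq:class} for a family of characters permuted by $\cS$. The construction commutes with restriction to subgroups of $\cS$.
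\end{pa}

\begin{lem}\label{lem:descent}
Let $G=\SL_n^\eps(q)$ be quasisimple, with $\eps=1$ if $n=2$. Let $\mathcal G$ be the set of characters of $G_n$ lying over $\Irr_{\ell'}(G)$. Let $\wh M\leqslant\wh G_n$ be full and contain $C$, put $\wt M=\wh M\cap G_n$, and assume that $M=\wh M\cap G$ contains $N_G(P)$. Suppose that there is an $\cA$-equivariant injection $\mathcal G\to\Irr(\wt M)$, $\chi\mapsto\psi$, with
\[
c(\chi)=c(\psi),\qquad\omega_\chi=\omega_\psi,\qquad\chi(1)_\ell=\psi(1)_\ell .
\]
Then $(G,M)$ has a McKay bimodule.
\end{lem}

\begin{proof}
By \ref{pa:relative}, $\cA(\wt M)$ acts on $\wt X=\bigoplus\Hom_K(V_\psi,V_\chi)$, with $\wt M$ acting by conjugation. In particular $C$ acts trivially. The eigenspaces of $\Lambda$ grade $\wt X$ by $C$, compatibly with the gradings of $KG_n$ and $K\wt M$ by the determinant. So $X=\wt X^\Lambda$ is a $(KG,KM)$-bimodule with an action of $\wh M/C\times\Gamma$, and $\wt X=KG_n\otimes_{KG}X$.

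Let $i$ be the central idempotent of $K\wt M$ given by the image of the injection. It is $\Lambda$-fixed, so it lies in $KM$. Then
\[
\End_{KG}(X)=\End_{KG_n}(\wt X)^\Lambda=(K\wt Mi)^{\Lambda,\mathrm{op}}=(KMi)^{\mathrm{op}}.
\]
Hence $X$ is multiplicity free and defines an injection $\Omega:\Irr_{\ell'}(G)\to\Irr(M)$.

The restrictions of $\chi$ to $G$ and of $\psi$ to $M$ are both sums of $|\Lambda_\chi|$ conjugate irreducible characters. So $\Omega$ takes values in $\Irr_{\ell'}(M)$. It is onto by the McKay theorem \cite{CS26}, applied to $G$ and $M$. Finally $\Aut(G)_M=\wh M/C$ if $n\geqslant3$. If $n=2$ the same holds after replacing $E$ by $\langle F_p\rangle$.
\end{proof}

\begin{pa}\label{pa:labels}
We recall the characters of $G_n$, see \cite[Chapter IV]{Mac95} and \cite{LS77,TV07}. Let $\mathfrak X$ be the direct limit of the groups $\Irr(\bG_1^{F^i})$ under the norm maps, so that $\mathfrak X^F=\Lambda$. A character $\chi\in\Irr(G_n)$ is labelled by partitions $\mu_\fo$, indexed by the $F$-orbits $\fo\subseteq\mathfrak X$, with $\sum|\fo||\mu_\fo|=n$. We use the convention in which the Steinberg character has a single row. The \emph{support} of $\chi$ is the union of the $\fo$ with $\mu_\fo\neq\emptyset$.

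The group $\cA$ permutes the orbits by $\theta\mapsto\lambda\cdot\sigma\theta e^{-1}$, and it carries the partitions along unchanged. With $\omega_\fo=\prod_{\theta\in\fo}\theta\in\Lambda$ we have
\begin{equation}\label{eq:degree}
\omega_\chi=\prod_\fo\omega_\fo^{|\mu_\fo|},\qquad
\chi(1)_{p'}=\pm\frac{\prod_{i=1}^n(Q^i-1)}{\prod_\fo\prod_h(Q^{|\fo|h}-1)},
\end{equation}
where $h$ runs over the hook lengths of $\mu_\fo$. For $L=G_m\times G_{n-m}$, the multiplicity in the Lusztig restriction ${}^*R_L(\chi)$ of the character labelled $(\alpha_\fo),(\beta_\fo)$ is $\pm\prod_\fo c^{\mu_\fo}_{\alpha_\fo\beta_\fo}$. These are Littlewood--Richardson coefficients, and the sign is $+$ if $\eps=1$.

Partitions will be added row by row. We define
\[
\nu(\chi)=\sum_\fo|\fo|\mu_\fo,\qquad n^\ev_\chi=\sum_{i}\nu(\chi)_i,\qquad\omega^\ev_\chi=\prod_{i}\prod_\fo\omega_\fo^{(\mu_\fo)_i},
\]
where $i$ runs over the indices with $\nu(\chi)_i$ even. The pair $(n_\chi^\ev,\omega_\chi^\ev)$ is even and is fixed by $\cA_\chi$.
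\end{pa}

\section{GGGRs and the Class $c(\chi)$}\label{sec:gggr}

\begin{pa}\label{pa:B}
Let $J_m$ be the antidiagonal matrix with entries $1,-1,1,\dots$, and let
\[
h_m(t)=\diag(t^{m-1},t^{m-3},\dots,t^{1-m}).
\]
Then $\det J_m=1$ and $(J_m\gamma)^2=(-1)^{m-1}$. Let $\mathbf B\leqslant\bG_2\rtimes E^\natural$ be generated by $F_p$, by $\wt\gamma=J_2\gamma$, and by the matrices $\zeta h_2(t)$ with $\zeta\in\overline\F_p^\times$ and $t^2\in\F_p^\times$. Put $F'=F$ if $\eps=1$ and $F'=J_2F$ if $\eps=-1$, and let $B=C_{\mathbf B}(F')/\langle F'\rangle$. Recording the image in $E$ and the value of $t^2$ gives an exact sequence
\[
1\longrightarrow C\longrightarrow B\longrightarrow E\times\F_p^\times\longrightarrow1 .
\]

Let $\nu$ be a partition of $n$, and let $n^\ev$ be the sum of its even parts. We define a homomorphism $\mathbf B\to\bG_n\rtimes E^\natural$ by
\[
F_p\mapsto F_p,\qquad\wt\gamma\mapsto\Big(\bigoplus_iJ_{\nu_i}\Big)\gamma,\qquad\zeta h_2(t)\mapsto\bigoplus_i\zeta_ih_{\nu_i}(t),
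\]
where $\zeta_i=\zeta$ for $\nu_i$ even and $\zeta_i=1$ for $\nu_i$ odd. By Lang's theorem the image of $F'$ is conjugate to $F$ under $\SL_n(\overline\F_p)$. Using this to identify $\bG_n^{F'}$ with $G_n$, we get a homomorphism $\iota_\nu:B\to\wh G_n$ over $E$ with $\det\iota_\nu(b)=(\det b)^{n^\ev/2}$.
\end{pa}

\begin{pa}
Let $\sigma\in\Gamma$ raise $p$th roots of unity to the power $k_\sigma\in\F_p^\times$. For $a\in\cA$ choose $b_a\in B$ above $(e,k_\sigma)$, and write $b_ab_{a'}=z(a,a')b_{aa'}$ with $z(a,a')\in C$. For an even pair $(m,\omega)$ put
\begin{equation}\label{eq:theta}
\Theta_{m,\omega}(a,a')=\lambda(e(\det b_{a'}))^{m/2}\,\omega(z(a,a'))^{-1}.
\end{equation}
The function $z$ is a cocycle, and $\det b_a\cdot e(\det b_{a'})=z(a,a')^2\det b_{aa'}$. It follows that \eqref{eq:theta} is a $2$-cocycle with values in the functions on even pairs. Let $\Theta(m,\omega)$ be the resulting class on the stabiliser of $(m,\omega)$.

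By \ref{pa:product}, for any finite family of even pairs permuted by $\cS$,
\begin{equation}\label{eq:mult}
\prod_i\Theta(m_i,\omega_i)=\Theta\Big(\sum_im_i,\prod_i\omega_i\Big).
\end{equation}
On the stabiliser of any pair $(m,\omega)$, the coboundary of $a\mapsto\omega(\det b_a)$ is $\Theta_{2m,\omega^2}^{-1}$. Thus
\begin{equation}\label{eq:double}
\Theta(2m,\omega^2)=1.
\end{equation}
In particular all the classes $\Theta(m,\omega)$ have order at most $2$.
\end{pa}

\begin{pa}
We need one more class. If $\eps=1$, let $\wh E=\Z/f\times\langle\wh\gamma\rangle$, where $\wh\gamma$ has infinite order and lifts $\gamma$, and put $u=\wh\gamma^2$. If $\eps=-1$, let $\wh E=\langle F_p\rangle\cong\Z$ and $u=F_p^{2f}$. In both cases $\wh E/\langle u\rangle=E$. Let $\kappa:E\times E\to\Z$ be a factor set of this extension, and define
\[
\tau=[Q^{\kappa(e,e')}]\in H^2(\cA,K^\times).
\]
\end{pa}

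\begin{lem}\label{lem:tau}
We have $\tau^2=1$, and $\tau=1$ if $d$ is odd. If $\tau$ is non-trivial on a $2$-subgroup $\cS\leqslant E\times\Gamma$, then $\cS$ contains an element $(\gamma,\sigma)$ with $\sigma$ fixing all $\ell'$-roots of unity.
\end{lem}

\begin{proof}
The class $[\xi^\kappa]$ is trivial whenever some homomorphism $\wh E\to\Q_\ell^\times$ sends $u$ to $\xi$. This holds for $\xi=q^2$. If $d$ is odd, then $Q$ is a $2^i$th power in $\Z_\ell^\times$ for all $i$, so it also holds for some odd power of $Q$. This proves the first sentence.

For the second, note that $\tau=1$ if $\eps=1$ and $f$ is even. So we may assume that $E$ is cyclic, with unique involution $\gamma$. Let $\cS_0$ consist of the elements of $\cS$ acting trivially on the maximal unramified subfield $K_0$ of $K$. If $\cS_0$ has trivial image in $E$, then $\tau|_\cS$ is inflated from the cohomology of $\cS/\cS_0\leqslant\Gal(K_0/\Q_\ell)$ with values in the units of $K_0$. This cohomology vanishes. So the image of $\cS_0$ is a non-trivial $2$-group, and it contains $\gamma$.
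\end{proof}

\begin{pa}\label{pa:gggr}
We now recall the GGGR of type $\nu$, in the coordinates of \ref{pa:B}. The cocharacter $\bigoplus h_{\nu_i}$ grades the matrix algebra as $\bigoplus\mathfrak g_i$. Let $\mathbf U_i=1+\mathfrak g_{\geqslant i}$ and $U_i=\mathbf U_i^{F'}$ for $i=1,2$. Let $\Sigma:\mathbf U_2\to\mathbb G_a$ be the sum of the superdiagonal entries inside the diagonal blocks. Composing $\Sigma$ with the trace to $\F_p$ and a non-trivial character of $\F_p$ gives a linear character $\varphi$ of $U_2$. For each $a\in\cA$, the element $(\lambda,\iota_\nu(b_a),\sigma)$ fixes the idempotent of $\varphi$.

We have $\mathfrak g_1=\mathfrak h\oplus\mathfrak h'$, where $\mathfrak h$ maps the odd blocks to the even ones and $\mathfrak h'$ does the reverse. Both have dimension
\[
j(\nu)=\sum_{\nu_i\text{ odd},\ \nu_{i'}\text{ even}}\min(\nu_i,\nu_{i'}).
\]
The subgroups $\mathbf A=1+\mathfrak h$ and $\mathbf A'=1+\mathfrak h'$ are abelian. They are interchanged by $\wt\gamma$, and the commutator puts them in perfect duality in $\mathbf H=\mathbf U_1/\ker\Sigma$. So there is a unique simple $U_1$-module $\mathcal V$ lying over $\varphi$, of dimension $q^{j(\nu)}$. The GGGR is the module induced from $\mathcal V$.

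We use Kawanaka's theorem, which holds for all $p$, see \cite[3.2.18]{Kaw85} and \cite[\S\S14, 15]{Tay16}:
\begin{equation}\label{eq:kawanaka}
\dim\Hom_{U_1}(\mathcal V,V_\chi)=
\begin{cases}1&\text{if }\nu=\nu(\chi),\\0&\text{if }\nu\not\trianglelefteq\nu(\chi).\end{cases}
\end{equation}
The use of Hermitian varieties in the next proof follows an idea of Imai and Tsushima \cite{IT}.
\end{pa}

\begin{lem}\label{lem:heis}
Let $\wh B=B\times_E\wh E$. The group of all $(b,\sigma)\in\wh B\times\Gamma$ with $b$ above $k_\sigma$ acts semilinearly on $\mathcal V$, compatibly with its action on $U_1$. In this action $u$ acts as $Q^{\pm j(\nu)}$, and each $z\in C\setminus\{1\}$ has trace $\eps^{j(\nu)}$.
\end{lem}

\begin{proof}
Put $j=j(\nu)$ and $H=\mathbf H^{F'}$. The case $j=0$ is clear.

Let $\eps=1$. Let $i_A$ and $i_{A'}$ be the idempotents of the trivial characters of $\mathbf A^F$ and $\mathbf A'^F$. We take $\mathcal V$ to be the $\varphi$-part of $KHi_A$. The diagonal matrices in $B$, the element $F_p$ and the group $\Gamma$ act naturally on $KHi_A$. Let $(\wt\gamma,\wh\gamma)$ act by $x\mapsto\wt\gamma(x)i_A$. On the $\varphi$-part we have $i_Ai_{A'}i_A=q^{-j}i_A$, so $u$ acts as $q^{-j}$. An element $z\neq1$ permutes a basis indexed by $\mathbf A'^F$ and has one fixed point.

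Let $\eps=-1$. Then $\wh B$ is the subgroup of $\mathbf B$ generated by $F_p$ and the $F'$-fixed diagonal matrices, with $u=F'^2$. Both $\wh B$ and $H$ act on
\[
\mathbf Y=\{h\in\mathbf H\mid h^{-1}F'(h)\in\mathbf A'\}.
\]
The points of $\mathbf Y$ are the products $yF'(y)t$, where $y\in\mathbf A'$ and $t\in\mathbb G_a$ satisfy $t^q-t=[y,F'(y)]$. The right-hand side is a non-degenerate skew-Hermitian form. So over $\F_{q^2}$ the variety $\mathbf Y$ has the equation $t^q-t=c\sum_{i=1}^jy_i^{q+1}$, where $c^q=-c\neq0$.

By the K\"unneth formula, the $\varphi$-part of $H^*_c(\mathbf Y,K)$ is the $j$th tensor power of the $\varphi$-part of $H^1_c$ of the curve $t^q-t=cy^{q+1}$. The latter has dimension $q$. The Frobenius acts on it as $-q$, because the Hermitian curve is maximal over $\F_{q^2}$. Hence the $\varphi$-part of $H^j_c(\mathbf Y,K)$ is $\mathcal V$, and $u$ acts as claimed. The fixed points of $z\neq1$ are given by $y=0$, so its trace is $(-1)^j$.
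\end{proof}

\begin{lem}\label{lem:line}
If $\nu=\nu(\chi)$, then $C$ acts on the line $\Hom_{U_1}(\mathcal V,V_\chi)$ by $\omega_\chi^\ev$.
\end{lem}

\begin{proof}
Let $\nu^\ev$ and $\nu^\od$ consist of the even and the odd parts of $\nu$. The claim is clear if either is empty, so assume that neither is. For $z\neq1$, the centraliser of $\iota_\nu(z)$ is a Levi subgroup $L=G_{n^\ev}\times G_{n-n^\ev}$. Write $z$ for $\iota_\nu(z)$ and put $U_L=U_2\cap L$. Then $\varphi|_{U_L}$ induces the product of the GGGRs of types $\nu^\ev$ and $\nu^\od$.

As $z$ acts coprimely on $U_2$, the trace of $z$ on the $\varphi$-eigenspace of $V_\chi$ is
\[
\frac1{|U_2|}\sum_{y\in U_2}\chi(zy)\varphi(y)^{-1}=\frac1{|U_L|}\sum_{y\in U_L}\chi(zy)\varphi(y)^{-1}.
\]
Moreover $\chi(zy)={}^*R_L(\chi)(zy)$ for $y\in U_L$ by the character formula \cite[Chapter 12]{DM91}.

Suppose that a constituent of ${}^*R_L(\chi)$, with labels $(\alpha_\fo),(\beta_\fo)$, contributes to this sum. By \eqref{eq:kawanaka} we have $\nu^\ev\trianglelefteq\sum|\fo|\alpha_\fo$ and $\nu^\od\trianglelefteq\sum|\fo|\beta_\fo$. By the Littlewood--Richardson rule $\alpha_\fo\cup\beta_\fo\trianglelefteq\mu_\fo$. So if exactly $i$ of $\nu_1,\dots,\nu_t$ are even, then
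\[
\sum_{s\leqslant t}\nu_s\leqslant\sum_\fo|\fo|\Big(\sum_{s\leqslant i}(\alpha_\fo)_s+\sum_{s\leqslant t-i}(\beta_\fo)_s\Big)\leqslant\sum_\fo|\fo|\sum_{s\leqslant t}(\mu_\fo)_s=\sum_{s\leqslant t}\nu_s .
\]
Equality holds for every $\fo$ and $t$. Therefore $\alpha_\fo$ consists of the rows $(\mu_\fo)_s$ with $\nu_s$ even, and $\beta_\fo$ of the remaining rows. This constituent has multiplicity $\pm1$ in ${}^*R_L(\chi)$ and multiplicity $1$ in the GGGR. The trace is therefore $\pm\omega_\chi^\ev(z)$.

By Lemma \ref{lem:heis}, the character of $C$ on our line is $\delta\omega_\chi^\ev$ on $C\setminus\{1\}$, for a constant sign $\delta$. If $\eps=1$ then $\delta=1$. If $\eps=-1$ then $|C|\geqslant3$, so no linear character is constantly $-1$ on $C\setminus\{1\}$, and again $\delta=1$.
\end{proof}

\begin{thm}\label{thm:formula}
For every $\chi\in\Irr(G_n)$ we have
\[
c(\chi)=\Theta(n_\chi^\ev,\omega_\chi^\ev)\,\tau^{j(\nu(\chi))}.
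\]
In particular $c(\chi)^2=1$.
\end{thm}

\begin{proof}
Let $\nu=\nu(\chi)$. For $a\in\cA_\chi$, let $\rho(a)$ be the intertwiner of $(\lambda,\iota_\nu(b_a),\sigma)$ on $V_\chi$. Let $R(a)$ be the operator on $\mathcal V$ given by a lift of $(b_a,\sigma)$ to $\wh B\times\Gamma$. By \eqref{eq:class} and Lemma \ref{lem:heis},
\begin{align*}
\rho(a)\rho(a')&=c(a,a')\,\lambda(e(\det b_{a'}))^{-n^\ev/2}\,\iota_\nu(z(a,a'))\,\rho(aa'),\\
R(a)R(a')&=Q^{\pm j(\nu)\kappa(e,e')}\,z(a,a')\,R(aa').
\end{align*}
The two operators induce the same automorphism of $KU_1$. So $x\mapsto\rho(a)xR(a)^{-1}$ is a projective semilinear action on the line $\Hom_{U_1}(\mathcal V,V_\chi)$. By Lemma \ref{lem:line} its factor set is $c\cdot\Theta_{n^\ev,\omega^\ev_\chi}^{-1}\cdot Q^{\mp j(\nu)\kappa}$, and this must be a coboundary.
\end{proof}

\begin{lem}\label{lem:parity}
The parity of $j(\nu)$ is unchanged by removing a rim hook of even length. Moreover, modulo $2$,
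\[
j(\alpha+\beta)\equiv j(\alpha)+j(\beta)+|\alpha||\beta|+\sum_i\alpha_i\beta_i,\qquad j(\alpha+2\beta)\equiv j(\alpha).
\]
\end{lem}

\begin{proof}
We have $\sum_{i<i'}\min(\nu_i,\nu_{i'})=\sum(i-1)\nu_i$. The pairs of parts of equal parity contribute $\sum_{i<i'}\nu_i\nu_{i'}$ to this sum modulo $2$. Hence
\[
j(\nu)\equiv\binom{|\nu|}2+\sum_i\binom{\nu_i}2-\sum_i(i-1)\nu_i\pmod2 .
\]
This gives the first congruence, and the second follows because $j(2\beta)=0$. The last two terms together are the sum of the contents of $\nu$. Removing a rim hook of length $2t$ changes both this sum and $\binom{|\nu|}2$ by $t$ modulo $2$.
\end{proof}

\section{A Calculation in $\GL_2^\eps(q)$}\label{sec:rankone}

\begin{prop}\label{prop:rankone}
Let $\theta_1\neq\theta_2$ lie in $\Lambda$, and let $\cS\leqslant\cA$ permute the pairs $(1,\theta_1)$ and $(1,\theta_2)$. Put $s(a)=1$ if $a$ interchanges them and $s(a)=0$ otherwise. Then on $\cS$ we have
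\[
\Theta(2,\theta_1\theta_2)=\tau\cdot[Q^{s(a)s(a')}]\cdot[\lambda(-1)^{s(a')}].
\]
\end{prop}

\begin{proof}
By Theorem \ref{thm:formula} the left-hand side is $c(\chi)$, where $\chi\in\Irr(G_2)$ has support $\{\theta_1,\theta_2\}$. We compute $c(\chi)$ in a second way. Let $T=C\times C$ be the diagonal torus, $\mathbf U$ the upper unitriangular group, and $\dot s$ the permutation matrix of order $2$. We construct a $(KG_2,KT)$-bimodule $\mathcal Y$, on which $T$ acts through characters with two distinct components, with the following structure:
\begin{itemize}
\item the component for $(\theta_1,\theta_2)$ affords $\chi$;
\item $\Lambda\rtimes(\wh E\times\Gamma)$ acts compatibly on $\mathcal Y$;
\item there is an operator $\eta$ which commutes with $G_2$ and $\wh E\times\Gamma$, twists the action of $T$ by $\dot s$, and satisfies $\eta\lambda=\lambda(-1)\lambda\eta$;
\item $u$ and $\eta^2$ both act as the scalar $Q^{\pm1}$.
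\end{itemize}

If $\eps=1$, put $U=\mathbf U^F$ and take the relevant part of $K[G_2/U]$. Let $\lambda$ multiply $yU$ by $\lambda(\det y)^{-1}$, and let $F_p$ and $\Gamma$ act naturally. Put $\eta(yU)=\sum_{v\in U}yv\dot sU$, and let $\wh\gamma$ be $\eta$ composed with the involution $yU\mapsto\gamma(y)\dot sU$. These two maps commute. The usual quadratic relation gives $\eta^2=q$ on $\mathcal Y$.

If $\eps=-1$, take the relevant part of $H^1_c(\mathbf Y,K)$, where $\mathbf Y=\{y\in\bG_2\mid y^{-1}F(y)\in\mathbf U\}$. The determinant is a locally constant function $\mathbf Y\to C$, and this defines the action of $\Lambda$. The map $F_p$ preserves $\mathbf Y$, and so does $\eta(y)=F(y)\dot s$. We have $\eta^2=F^2=u$. The second column identifies the determinant one part of $\mathbf Y$ with the Fermat curve $y_1^{q+1}+y_2^{q+1}=1$. The non-trivial eigenspaces for scalar multiplication lie in $H^1$ of its projective completion. That curve is maximal over $\F_{q^2}$, so the Frobenius acts as $-q$.

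In both cases, for $a\in\cS$ the operator $\rho(a)=\wh a\,\eta^{s(a)}$ preserves the component of $(\theta_1,\theta_2)$. Here $\wh a$ is a lift of $a$ to $\Lambda\rtimes(\wh E\times\Gamma)$. Its factor set is $Q^{\pm(\kappa(e,e')+s(a)s(a'))}\lambda'(-1)^{s(a)}$. The classes involved have order at most $2$, and the cup product of $\{\pm1\}$-valued characters is symmetric. The formula follows.
\end{proof}

\begin{cor}\label{cor:rankone}
\begin{enumerate}
\item A $2$-subgroup of $\cA$ which fixes an odd pair is $\Lambda$-conjugate to a subgroup of $E\times\Gamma$.
\item On a subgroup of $E\times\Gamma$ fixing $\omega$, we have $\Theta(m,\omega)=\tau$ if $\omega\neq1$, and $\Theta(m,1)=1$.
\item Let $d$ be odd. Let $\cS$ act on $\{1,2\}$ through $s:\cS\to\Z/2$, and permute pairs $(d,\omega_1)$ and $(d,\omega_2)$ accordingly. Then $\Theta(2d,\omega_1\omega_2)=[\lambda(-1)^{s(a')}]$.
\end{enumerate}
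\end{cor}

\begin{proof}
(1) An odd power of the cocycle $a\mapsto\lambda$ is a coboundary. As the group is a $2$-group, the cocycle is itself a coboundary.

(2) Here \eqref{eq:theta} does not depend on $m$. Apply the proposition to $1$ and $\omega$.

(3) The class $\Theta(2d,\omega)$ is the pullback of $\Theta(2,\omega)$ along $(\lambda,e,\sigma)\mapsto(\lambda^d,e,\sigma)$. If $\omega_1\neq\omega_2$, apply the proposition, noting that $\tau=1$ and that $Q$ is a square in $\Q_\ell$. If $\omega_1=\omega_2$, then the left-hand side is trivial by \eqref{eq:double}, and $\lambda(-1)=1$ on $\cS$.
\end{proof}

\section{Cores and Quotients}\label{sec:cores}

\begin{assumption}
Write $n=wd+r$ with $w\geqslant1$ and $0\leqslant r<d$. Let $\val$ be the $\ell$-adic valuation and put $v_0=\val(Q^d-1)$.
\end{assumption}

\begin{pa}
The combinatorics in this section is the familiar one from \cite{Ols76,FS82}. For an orbit $\fo$ put $d_\fo=d/\gcd(d,|\fo|)$. For $\chi\in\Irr(G_n)$ let $w_\fo$ be the $d_\fo$-weight of $\mu_\fo$. Then $\sum_\fo(|\fo|d_\fo/d)w_\fo\leqslant w$. We say that $\chi$ has \emph{full weight} if $\sum w_\fo=w$. In that case $|\fo|$ divides $d$ whenever $w_\fo>0$.

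Let $\Pi$ be the set of characters of $G_d$ of full weight. Each is labelled by one orbit $\fo$ with $|\fo|$ dividing $d$, and by one of the $d_\fo$ hook partitions of $d_\fo$. We use these hooks, in order of leg length, to index the components of $d_\fo$-quotients.

A character $\chi$ of full weight then corresponds to two pieces of data. The first is the character $\chi_0\in\Irr(G_r)$ labelled by the $d_\fo$-cores. The second is a family of partitions $\mu^\pi$ ($\pi\in\Pi$), whose sizes $m_\pi$ add up to $w$. This correspondence is $\cA$-equivariant, and $\omega_\chi=\omega_{\chi_0}\prod\omega_\pi^{m_\pi}$. Put
\[
I=\{(\pi,i)\mid\pi\in\Pi,\ 1\leqslant i\leqslant m_\pi\}.
\]
An element $a\in\cA_\chi$ permutes $I$ by $v(a):(\pi,i)\mapsto(a\pi,i)$. We write $|v|\in\{0,1\}$ for the parity of a permutation $v$.
\end{pa}

\begin{prop}\label{prop:compare}
If $\chi$ has full weight, then on $\cA_\chi$ we have
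\begin{equation}\label{eq:compare}
c(\chi)=c(\chi_0)\cdot\prod_{(\pi,i)\in I}c(\pi)\cdot[\lambda(-1)^{d|v(a')|}].
\end{equation}
\end{prop}

\begin{proof}
All terms have order at most $2$, so we may restrict to a Sylow $2$-subgroup $\cS$ of $\cA_\chi$. Let $\cS^\natural$ be its preimage in $\Lambda\rtimes(E^\natural\times\Gamma)$. An orbit $O$ of $\cS^\natural$ on the support of $\chi$ gives an $\cS$-fixed pair $(|O|,\omega_O)$, where $\omega_O=\prod_{\theta\in O}\theta$.

Suppose that $\cS$ fixes no odd pair. Then every $|O|$ is even, so all parts of $\nu(\chi)$ and $\nu(\chi_0)$ are even. Theorem \ref{thm:formula} gives
\begin{equation}\label{eq:ratio}
c(\chi)=c(\chi_0)\,\Theta(wd,\omega_\chi/\omega_{\chi_0}).
\end{equation}
If $\cS$ does fix an odd pair, then by Corollary \ref{cor:rankone}(1) we may multiply $\chi$ by a linear character and assume that $\cS\leqslant E\times\Gamma$. We now separate two cases.

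\smallskip
\emph{Case 1: $d$ is odd.} Here $\tau=1$. By Corollary \ref{cor:rankone}(1) and (2), the class $c$ of any character is trivial on any $2$-subgroup of its stabiliser which fixes an odd pair. Since $\cS_\pi$ fixes $(d,\omega_\pi)$, the product over $I$ in \eqref{eq:compare} is trivial. If $\cS\leqslant E\times\Gamma$, then the other terms are trivial too.

Otherwise $\cS$ has no fixed point on $I$. Being a $2$-group, it then preserves a partition of $I$ into subsets of size two. By \eqref{eq:mult} and Corollary \ref{cor:rankone}(3), $\Theta(wd,\omega_\chi/\omega_{\chi_0})$ is the product over these subsets of the classes $[\lambda(-1)^{s(a')}]$. The transfers of the characters $s$ add up to $|v|$. So this product is $[\lambda(-1)^{|v(a')|}]$, and \eqref{eq:ratio} gives the result.

\smallskip
\emph{Case 2: $d$ is even.} The last term of \eqref{eq:compare} is trivial. We claim that $c(\pi)=\Theta(d,\omega_\pi)$ for $\pi\in\Pi$. Let $\fo$ be the orbit of $\pi$. If $|\fo|$ is even, then all parts of $\nu(\pi)$ are even and the claim holds. If $|\fo|$ is odd, then $d_\fo$ is even and $j(\nu(\pi))$ is even by Lemma \ref{lem:parity}. In that case $(n^\ev_\pi,\omega^\ev_\pi)$ and $(d,\omega_\pi)$ both have the form $(2t|\fo|,\omega_\fo^{2t})$. So both sides of the claim are trivial by \eqref{eq:double}.

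By \eqref{eq:mult} it remains to prove \eqref{eq:ratio} when $\cS\leqslant E\times\Gamma$. If $\tau|_\cS=1$, then all its terms are trivial by Corollary \ref{cor:rankone}(2). So assume that $\tau|_\cS\neq1$. By Lemma \ref{lem:tau}, some element of $\cS^\natural$ inverts the $\ell'$-parts of all elements of the support.

Consider an orbit $O$. Its elements all have the same order, and $\omega_O$ is an $\ell'$-element because $\ell\nmid|C|$. If the $\ell'$-parts of its elements have order greater than $2$, they cancel in pairs. If their $\ell$-parts are non-trivial, then $d$ divides $|O|$. Hence either $|O|$ is even and $\omega_O=1$, or $O$ is $\{1\}$ or $\{\zeta\}$, where $\zeta\in\Lambda$ has order $2$.

Let $\alpha=\mu_{\{1\}}$ and $\beta=\mu_{\{\zeta\}}$, with $\beta=\emptyset$ if $p=2$. Then $\nu(\chi)=\alpha+\beta+2\mu$ for some partition $\mu$, and $\omega^\ev_\chi=\zeta^{\sum\alpha_i\beta_i}$. Theorem \ref{thm:formula}, Corollary \ref{cor:rankone}(2) and Lemma \ref{lem:parity} now give
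\[
c(\chi)=\tau^{j(\alpha+\beta)+\sum\alpha_i\beta_i}=\tau^{j(\alpha)+j(\beta)+|\alpha||\beta|}.
\]
The same formula holds for $\chi_0$, with $\alpha$ and $\beta$ replaced by their $d$-cores. As $d$ is even, Lemma \ref{lem:parity} shows that $c(\chi)=c(\chi_0)$. Also $\omega_\chi=\omega_{\chi_0}$, so \eqref{eq:ratio} holds.
\end{proof}

\begin{lem}\label{lem:degrees}
We have $\Pi=\Irr_{\ell'}(G_d)$. Let $\chi\in\Irr(G_n)$ lie over a character of $\SL_n^\eps(q)$ of $\ell'$-degree. Then $\chi$ has full weight, each $\mu^\pi$ labels a character of $\mathfrak S_{m_\pi}$ of $\ell'$-degree, and $\chi(1)_\ell=(w!/\prod m_\pi!)_\ell$. Moreover one of the following holds:
\begin{enumerate}
\item $w!/\prod m_\pi!$ is prime to $\ell$;
\item $d=1$, $n=\ell^t$, and the $\pi$ with $m_\pi\neq0$ form a coset of the subgroup of order $\ell$ in $\Lambda$, each having $m_\pi=\ell^{t-1}$.
\end{enumerate}
\end{lem}

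\begin{proof}
We have $\val(Q^i-1)=v_0+\val(i/d)$ if $d\mid i$, and $\val(Q^i-1)=0$ otherwise. Put $u_\fo=|\fo|d_\fo/d$. For any $\chi\in\Irr(G_n)$, \eqref{eq:degree} gives
\[
\val\chi(1)=v_0\Big(w-\sum_\fo w_\fo\Big)+\val\frac{w!}{\prod_\fo\prod_hu_\fo h},
\]
where $h$ runs over the hook lengths of the $d_\fo$-quotient of $\mu_\fo$. The fraction is an integer, because $\prod_\fo u_\fo^{w_\fo}w_\fo!$ divides $(\sum u_\fo w_\fo)!$. In the case of full weight it equals $w!/\prod m_\pi!$ times the product of the degrees of the $\mu^\pi$. This proves the first statement.

Now let $\chi$ be as in the lemma, so that $\val\chi(1)=\val|\Lambda_\chi|=:b$. If $b=0$, the formula gives all the claims, with (1). Let $b>0$. Then $d=1$ and $b\leqslant v_0$.

If $\chi$ does not have full weight, then $\sum(|\fo|-1)|\mu_\fo|=1$. So exactly one orbit in the support has size greater than $1$, and it has size $2$. This orbit is stable under multiplication by an element of order $\ell$, which is impossible. So $\chi$ has full weight.

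A subgroup of $\Lambda_\chi$ of order $\ell^b$ acts freely on the support. Put $n'=n/\ell^b$. Then $n!/\prod m_\pi!$ is the product of $n!/(n'!)^{\ell^b}$ and the $\ell^b$th power of a multinomial coefficient for $n'$. The first factor has valuation $s(\ell^b-1)/(\ell-1)$, where $s$ is the $\ell$-adic digit sum of $n'$. As this is at most $b$, we get $b=s=1$, and all other factors of $\chi(1)$ are prime to $\ell$. Since $n'$ is a power of $\ell$, the multinomial coefficient for $n'$ has a single part. This is (2).
\end{proof}

\section{The Inductive Condition for Type $\mathsf A$}\label{sec:proof}

\begin{assumption}
Let $G=\SL_n^\eps(q)$ be quasisimple of order divisible by $\ell$, with $\eps=1$ if $n=2$. Let $\mathcal G$ be as in Lemma \ref{lem:descent}.
\end{assumption}

\begin{pa}\label{pa:N}
Let $P_0$ be a Sylow $\ell$-subgroup of $G_d$. Put $\wh N=N_{\wh G_d}(P_0)$ and $N=\wh N\cap G_d$. If $d=1$, then $N=C$. If $d>1$, then $P_0$ lies in a cyclic torus $T$ of order $|Q^d-1|$, which is the centraliser of each non-trivial element of $P_0$. In that case $N=T.d$ and $P_0\leqslant[N,N]$. In both cases $\wh N$ is full.

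By Proposition \ref{prop:cyclic}, or trivially if $d=1$, there is an $\cA$-equivariant bijection $\Pi\to\Irr(N)$, $\pi\mapsto\pi'$, with
\[
c(\pi')=c(\pi),\qquad\omega_{\pi'}=\omega_\pi .
\]
\end{pa}

\begin{pa}
Let $L_i\leqslant\mathfrak S_{\ell^i}$ be the $i$-fold iterated wreath product of $\AGL_1(\ell)$. For $m$ with $\ell$-adic expansion $\sum m_i\ell^i$, put
\[
W(m)=\prod_iL_i\wr\mathfrak S_{m_i}\leqslant\mathfrak S_m .
\]
This group is $\ell$-solvable and contains a Sylow normaliser of $\mathfrak S_m$ \cite{Ols76}. In particular it is self-normalising.

The $\ell$ irreducible characters of $\AGL_1(\ell)$ have $\ell'$-degree and are realisable over $\Q_\ell$. By the character theory of wreath products, all of $\Irr_{\ell'}(W(m))$ is realisable over $\Q_\ell$. This set has the same size as $\Irr_{\ell'}(\mathfrak S_m)$. For each $m$ we fix a bijection $\mu\mapsto\eta_\mu$ from the partitions labelling $\Irr_{\ell'}(\mathfrak S_m)$ to the corresponding $\Q_\ell W(m)$-modules.

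Let $\wh M\leqslant\wh G_n$ consist of the products $v\cdot(x_0;x_1,\dots,x_w)$. Here $x_0\in\wh G_r$ and $x_1,\dots,x_w\in\wh N$ have the same image in $E$ and are placed block diagonally, and $v\in W(w)$ permutes the last $w$ blocks. Then $\wh M$ is full and
\[
\wt M=\wh M\cap G_n=G_r\times(N\wr W(w)).
\]
This group is $\ell$-solvable, because $G_r$ is an $\ell'$-group.
\end{pa}

\begin{pa}\label{pa:psi}
Let $\chi\in\mathcal G$. We identify $I$ with $\{1,\dots,w\}$ in such a way that $v(\cA_\chi)\leqslant W(w)$, and that the stabiliser in $W(w)$ of the function $(\pi,i)\mapsto\pi$ is $\prod_\pi W(m_\pi)$.

In case (1) of Lemma \ref{lem:degrees} the $m_\pi$ add up without carrying in base $\ell$. We let $W(w)$ permute the orbits of equal size of all the groups $W(m_\pi)$. In case (2) we have $W(w)=W(\ell^{t-1})\wr\AGL_1(\ell)$. We let the top group act on the coset of $\Lambda$ by affine maps, as $\cA_\chi$ does. In both cases the identification is unique up to $W(w)$ and is compatible with $\cA$.

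Let $\psi$ be the character of $\wt M$ induced from the module
\begin{equation}\label{eq:module}
V_{\chi_0}\otimes\bigotimes_\pi\big(V_{\pi'}^{\otimes m_\pi}\otimes\eta_{\mu^\pi}\big)
\end{equation}
for $G_r\times\prod_\pi N\wr W(m_\pi)$. Here $v\in W(m_\pi)$ acts on $V_{\pi'}^{\otimes m_\pi}$ by permuting the factors and multiplying by $\omega_\pi(-1)^{|v|}$.
\end{pa}

\begin{prop}\label{prop:local}
The map $\chi\mapsto\psi$ is an $\cA$-equivariant injection $\mathcal G\to\Irr(\wt M)$ with $c(\chi)=c(\psi)$, $\omega_\chi=\omega_\psi$ and $\chi(1)_\ell=\psi(1)_\ell$.
\end{prop}

\begin{proof}
Clifford theory shows that $\psi$ is irreducible and determines $\chi$. The central characters agree by construction. The $\ell$-parts of the degrees agree by Lemma \ref{lem:degrees}.

For $e\in E$ choose $n_e\in\wh N$ above $e$ with determinant $1$, and write $n_en_{e'}=y(e,e')n_{ee'}$. Given $a\in\cA$, take intertwiners $V_{\chi_0}\to V_{a\chi_0}$ for $(\lambda,e,\sigma)$ and $V_{\pi'}\to V_{a\pi'}$ for $(\lambda,n_e,\sigma)$. Let $\sigma$ act on the scalars of each $K\otimes\eta_{\mu^\pi}$. The tensor product of these maps sends the module \eqref{eq:module} of $\chi$ to that of $a\chi$. It intertwines the action of $(\lambda,(e;n_e,\dots,n_e),\sigma)$. For a permutation $v\in W(m_\pi)$ this holds because
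\[
\det v=(-1)^{d|v|}\qquad\text{and}\qquad\omega_{a\pi}(-1)=\lambda(-1)^d\omega_\pi(-1).
\]
This proves equivariance.

Now let $a\in\cA_\chi$. Follow the map above by the permutation of the tensor factors given by $v(a)$. We obtain an operator $R(a)$ on \eqref{eq:module} which intertwines $(\lambda,x_a,\sigma)$, where $x_a=v(a)(e;n_e,\dots,n_e)$. Put $y=(1;y(e,e'),\dots,y(e,e'))$, so that $x_ax_{a'}=yx_{aa'}$. The map $v$ is a homomorphism and the modules $\eta_\mu$ are defined over $\Q_\ell$. Hence
\[
R(a)R(a')=c_{\chi_0}(a,a')\prod_{(\pi,i)\in I}c_{\pi'}(a,a')\cdot y\,R(aa'),
\]
where $c_{\chi_0}$ and $c_{\pi'}$ are the cocycles from \eqref{eq:class}.

The induced operators on $V_\psi$ satisfy the same relation, and $\det x_{a'}=(-1)^{d|v(a')|}$. By \eqref{eq:class}, \ref{pa:product} and \ref{pa:N}, the class $c(\psi)$ is the right-hand side of \eqref{eq:compare}. So it equals $c(\chi)$.
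\end{proof}

\begin{thm}\label{thm:main}
There is an $\ell$-solvable subgroup $M$ of $G$ such that $(G,M)$ has a McKay bimodule.
\end{thm}

\begin{proof}
Assume first that we do not have $n=\ell=3$, $d=1$ and $v_0=1$. By \cite[Theorem 5.14]{Mal07}, a Sylow normaliser of $G$ lies in the normaliser of a Sylow $\Phi$-torus, where $\Phi(q)=\pm\Phi_d(Q)$. Up to conjugacy, the normaliser of this torus in $G_n$ is $G_r\times(N\wr\mathfrak S_w)$. So we may choose $P$ such that $N_G(P)$ lies in this group and its image in $\mathfrak S_w$ lies in $W(w)$. Then $N_G(P)\leqslant M=\wt M\cap G$. The result follows from Proposition \ref{prop:local} and Lemma \ref{lem:descent}.

In the remaining case take $M=N_G(P)$. Let $S=G/Z(G)$ and $\bar P=P/Z(G)\cong3^2$. Then $N_S(\bar P)=\bar P\rtimes Q_8$, and the normaliser of $\bar P$ in $\PGL_3^\eps(q)$ is $\bar P\rtimes\SL_2(3)$, see \cite[Tables 8.3 and 8.5]{BHR}. As $Z(G)=[P,P]$, all characters of $G$ and $M$ of $3'$-degree are trivial on $Z(G)$. It is enough to find an equivariant bijection and to extend each of these characters to a semilinear representation of its stabiliser in $\Aut(S)\times\Gamma$ or $\Aut(S)_{\bar P}\times\Gamma$.

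The group $\bar P\rtimes Q_8$ has six irreducible characters, all rational. They are the trivial character, characters of degrees $2$ and $8$, and three further linear characters. The Frattini argument applied to $Q_8$ gives a homomorphism $\Aut(S)_{\bar P}\to\AGL_2(3)$ extending the natural embedding of $\bar P\rtimes Q_8$. Each of the six characters extends to a $\Q_3$-representation of its stabiliser in $\AGL_2(3)$. For degree $8$ use the permutation representation on nine points. For degree $2$ use $\GL_2(3)\leqslant\GL_2(\Z_3)$. For the non-trivial linear characters use that a Sylow $2$-subgroup of $\GL_2(3)$ has elementary abelian abelianisation.

By the McKay theorem $G$ also has six characters of $3'$-degree. They are the three unipotent characters and the three constituents of the character $\chi$ of $G_3$ whose support is the subgroup $\Lambda_3\leqslant\Lambda$ of order $3$. These four characters of $G_3$ are trivial on $C$, and their classes are trivial by Theorem \ref{thm:formula}, since $\tau=1$. So the unipotent characters extend as required. Moreover $\Lambda_3\rtimes(E\times\Gamma)$ acts on $V_\chi$. The fixed space of $\Lambda_3$ is one of the three constituents, and it extends to its stabiliser $(S\rtimes E)\times\Gamma$. Its conjugates give the other two.

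Finally, $v_0=1$ implies $3\nmid f$. So $\mathrm{Out}(S)=C_3\rtimes E$ with $|E|$ prime to $3$. The subgroup $C_3$ acts regularly on the three constituents of $\chi$, and also on the three non-trivial linear characters of $\bar P\rtimes Q_8$. The point stabilisers are complements to $C_3$, and hence are conjugate. We can therefore match these two triples equivariantly. We match the three remaining characters on each side arbitrarily.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By \cite{RS,Ruh21,Joh22} we may assume that $\ell$ is odd, and that $S$ is not isomorphic to a group of Lie type in characteristic $\ell$. If $\SL_n^\eps(q)$ is the universal covering group of $S$, apply Theorem \ref{thm:main} and Lemma \ref{lem:bimodule}(1). The subgroup $M$ is proper because it is $\ell$-solvable.

Otherwise $S$ is one of
\[
\PSL_2(4),\ \PSL_2(9),\ \PSL_3(2),\ \PSL_3(4),\ \PSL_4(2),\ \PSU_4(2),\ \PSU_4(3),\ \PSU_6(2).
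\]
Recall that $\PSU_4(2)\cong\mathrm{PSp}_4(3)$. In each case that remains under our hypotheses, a Sylow $\ell$-subgroup $P$ of the universal covering group $G$ has order $\ell$. As $G$ is perfect, Burnside's transfer theorem gives $P\leqslant[N,N]$ for $N=N_G(P)$. Apply Proposition \ref{prop:cyclic} with $\cW=\Aut(G)_P\times\Gamma$ and $Z=Z(G)$. By \ref{pa:relative} we obtain a McKay bimodule for $(G,N)$, and Lemma \ref{lem:bimodule}(1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
If $Y$ is $\ell$-solvable, this is Turull's theorem \cite{Tur13}. This includes the cases where $\SL_n^\eps(q)$ is solvable in the last sentence of the statement. Otherwise combine Theorem \ref{thm:main} with Lemma \ref{lem:bimodule}(2).
\end{proof}

\end{document}
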